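\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\LG}{{}^{L}G}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bT}{\mathbf T}
\newcommand{\bc}{\mathbf c}
\newcommand{\Wt}{\mathsf W}
\newcommand{\univ}{\mathrm{univ}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\MTM}{MTM}
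\DeclareMathOperator{\Nahm}{Nahm}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Hyperholomorphic branes from geometric Langlands]{Hyperholomorphic branes from the geometric Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for any semisimple group $G$, the geometric Langlands transform of a semisimple holonomic $D$-module on $\Bun_G$ is a $(B,B,B)$-brane over the moduli space of irreducible local systems: its support is trianalytic, and along the strata of a hyperk\"ahler stratification it consists of hyperholomorphic bundles for Hitchin's metric. This is the $D$-module form of a prediction of Kapustin and Witten. We obtain a filtered version for the branes of all real forms of $G$.
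\end{abstract}

\maketitle

\section{Introduction}

The Hitchin fibrations \cite{N2} of a complex semisimple group $G$ and of its Langlands dual $\LG$ are generically dual torus fibrations \cite{HT,DP}. Both total spaces are hyperk\"ahler \cite{N1}, and Kapustin and Witten \cite{KW} predicted that mirror symmetry respects this structure. A $(B,A,A)$-brane, such as a complex Lagrangian subvariety with a flat bundle, should be dual to a $(B,B,B)$-brane, such as a hyperholomorphic bundle on a hyperk\"ahler subvariety. The input of this prediction is algebraic, whereas the output solves a non-linear differential equation involving Hitchin's metric.

\smallbreak

Higgs bundles for a real form of $G$ are the basic example of a $(B,A,A)$-brane. Hitchin \cite{Hchar} proposed a dual brane for $U(m,m)$, and Baraglia and Schaposnik \cite{BS} conjectured its support in general. Bradlow, Branco and Schaposnik \cite{BBS} examined $SO_0(1,3)$ and $SO^*(4)$. They drew attention to the role of the unknown hyperholomorphic sheaf, and to the lack of a Fourier--Mukai transform on the singular fibres where these branes lie.

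\smallbreak

The evidence for the prediction has come from examples, in which a candidate built from universal or Dirac--Higgs bundles is compared with a given Lagrangian \cite{Hchar,Gai,FJ,HH}. Categories of $(B,B,B)$-branes have been developed in \cite{FH,Han,CF}, and twistor structures on Hecke eigensheaves in genus two are studied in \cite{DPS}. In the abelian case Schnell \cite{Sch} proved that Fourier--Mukai transforms of holonomic $D$-modules have hyperk\"ahler jump loci, and conjectured that they are ``hyperk\"ahler perverse sheaves''. For non-abelian $G$ we know of no earlier result showing that the dual of a general brane has hyperk\"ahler support, or that it carries a hyperholomorphic connection.

\smallbreak

In this paper we prove both statements over the irreducible locus. Following \cite{KW,Gai}, we represent a $(B,A,A)$-brane by its quantization, a holonomic $D$-module on the stack $\Bun_G$ of $G$-bundles. The role of mirror symmetry is then played by the geometric Langlands equivalence, established in the series of papers that begins with \cite{GLC1} and ends with \cite{GLC5}. No smoothness condition on spectral curves is involved.

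\subsubsection*{Summary of main methods and results}
Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$, and let $\M$ be the hyperk\"ahler orbifold of irreducible $\LG$-local systems on $\Sigma$. For a $D$-module $M$ on $\Bun_G$, let $\widehat M$ be the restriction to $\M$ of its Langlands transform. All functors, including restrictions and fibres, are derived. The terms below are defined in {\it Section \ref{general}}.

\smallbreak
\noindent{\bf Theorem A.} {\it Let $G$ be a connected complex semisimple group and $M$ a semisimple holonomic $D$-module on $\Bun_G$. Then $\widehat M$ is a perfect complex, and:
\begin{enumerate}
\item its support and all its jump loci $\{\sigma\in\M:\dim H^i(\widehat M_\sigma)\ge m\}$ are trianalytic;
\item there is a finite hyperk\"ahler stratification of $\M$ such that, on each stratum $S$, every $H^i(\widehat M|_S)$ is a vector bundle with a unitary hyperholomorphic connection.
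\end{enumerate}}
\smallbreak

Irregular singularities are allowed. The connection is constructed from the Whittaker coefficients of $M$, and Remark \ref{unique} characterizes it. The brane of a real form is a direct image of a semisimple module, and for such branes we prove the following.

\smallbreak
\noindent{\bf Theorem B.} {\it Let $\pi:\cY\to\Bun_G$ be a quasi-projective morphism, $M_0$ a semisimple holonomic $D$-module on $\cY$, and $M=\pi_*M_0$. Then $\widehat M$ is a perfect complex with trianalytic support and jump loci. On the strata $S$ of a finite hyperk\"ahler stratification, every $H^i(\widehat M|_S)$ is a vector bundle with a filtration whose graded pieces are unitary hyperholomorphic bundles. This applies in particular to the brane of every real form of $G$.}
\smallbreak

The proofs have three steps. In {\it Section \ref{nahm}} we twist a twistor $D$-module on $\Sigma^k$, in the sense of Simpson, Sabbah and Mochizuki \cite{Smts,Sab,Mwild,Mmixed}, by the universal harmonic bundle, and show that its cohomology is hyperholomorphic. This extends the Dirac--Higgs bundle of \cite{Hchar}. The twistor method goes back to Bonsdorff \cite{Bon} for Nahm transforms of Higgs bundles, and the idea that jump loci are trianalytic to Simpson \cite{Srank1}.

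In {\it Section \ref{diagonal}} we prove a finite and split form of Beilinson's spectral projector (see \cite[Section 15]{AGKRRV}). It presents $H^i(\widehat M|_S)$ by generators and relations in terms of finitely many Nahm transforms of Whittaker coefficients of $M$. In {\it Section \ref{dual}} we lift this presentation to twistor $D$-modules, which proves Theorem B. For semisimple $M$ only one weight survives, because a Hecke eigensheaf has a one-dimensional Whittaker coefficient. This proves Theorem A. Real forms, and the questions that remain open, are discussed in {\it Section \ref{real}}.

\section{Higgs bundles and the Langlands transform}

\subsection{General features}\label{general}
Let $\LS=\Maps(\Sigma_\dR,B\LG)$ be the derived stack of de Rham $\LG$-local systems. It is of finite type \cite[Section 10]{AG}. The open substack $\M$ of local systems with no reduction to a proper parabolic subgroup is its stable locus in the sense of geometric invariant theory \cite{Smod}. It is a smooth separated Deligne--Mumford stack, and differential-geometric notions on it are understood in orbifold charts.

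Non-abelian Hodge theory \cite{N1,S92} identifies $\M$ with the hyperk\"ahler orbifold of irreducible solutions $(A,\Phi)$ of Hitchin's equations. Its complex structures $J_\lambda$, $\lambda\in\mathbb P^1$, satisfy $J_{-1/\bar\lambda}=-J_\lambda$. For $\lambda\in\C$ the space $(\M,J_\lambda)$ parametrizes the $\lambda$-connections
\begin{equation}\label{lambda}
(\bar\partial_A+\lambda\Phi^*,\ \lambda\partial_A+\Phi).
\end{equation}
Thus $J_0$ is the complex structure of Higgs bundles and $J_1$ is that of $\LS$. For a hyperk\"ahler manifold $S$, we always give $S\times\C\subset S\times\mathbb P^1$ the complex structure of the twistor space.

Let $I$ be a non-empty finite set and $W$ a finite-dimensional representation of $\LG^I$. Each $\sigma\in\M$ gives a harmonic bundle $(W_\sigma,h)$ on $\Sigma^I$, and the underlying flat bundles form an algebraic family $W_\univ$. The hyperk\"ahler quotient construction gives this family a unitary connection $\nabla$ in the directions of $\M$. Its curvature has type $(1,1)$ for every $J_\lambda$, and its $(0,1)$-part for $J_\lambda$ commutes with \eqref{lambda} (see \cite[Section 7]{HH}). Hence $\nabla^{0,1}_{J_\lambda}$, $\bar\partial_\lambda$ and \eqref{lambda} define a holomorphic bundle $\cW$ on $(\M\times\C)\times\Sigma^I$, with a holomorphic $\lambda$-connection along $\Sigma^I$. Its restriction to $\lambda=1$ is $W_\univ$.

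\begin{definition}
A Zariski closed subset of $\M$ is {\it trianalytic} if it is complex analytic for every $J_\lambda$. A {\it hyperk\"ahler stratification} is a finite partition of $\M$ into connected, smooth, locally closed substacks with trianalytic closures. In particular the strata are hyperk\"ahler suborbifolds.

A {\it (unitary) hyperholomorphic bundle} on a stratum is a $J_1$-holomorphic vector bundle with a compatible connection which preserves a positive definite Hermitian metric and has curvature of type $(1,1)$ for every $J_\lambda$.
\end{definition}

\begin{lemma}\label{strata}
Any finitely many trianalytic subsets are unions of strata of a common hyperk\"ahler stratification. A closed union of strata is trianalytic.
\end{lemma}

\begin{proof}
A complex analytic set is smooth exactly where it is a $C^\infty$ submanifold. Its irreducible components are the closures of the connected components of its smooth locus. Neither description involves the complex structure. So trianalytic sets are stable under taking singular loci and irreducible components, as well as under finite unions and intersections. The first claim follows by Noetherian induction. For the second, a closed union of strata is the union of their closures.
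\end{proof}

\subsection{The Langlands transform}\label{langlands}
We fix a square root of the canonical bundle, which identifies the half-twisted $D$-modules of \cite{GLC1} with ordinary ones. A $D$-module on a stack is {\it semisimple holonomic} if it is so on every smooth chart of finite type. This condition is local in the smooth topology.

A representation $W$ of $\LG^I$ defines a Hecke functor
\[H_W:D(\Bun_G)\to D(\Bun_G\times\Sigma^I),\qquad H_W(M)=h_{1*}(\mathcal S_W\otimes^!h_2^!M).\]
Here $h_1$ and $h_2$ are the projections of the Hecke stack to $\Bun_G\times\Sigma^I$ and to $\Bun_G$, and $\mathcal S_W$ is the Satake sheaf \cite{MV}. A surjection $I\to J$, possibly bijective, gives a closed embedding $\delta:\Sigma^J\to\Sigma^I$ and, by restriction, a representation $W_J$ of $\LG^J$. We use the following standard properties.
\begin{itemize}
\item $\mathcal S_W$ is functorial in $W$, and $\delta^!\mathcal S_W\cong\mathcal S_{W_J}$.
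\item $h_1$ is projective on the support of $\mathcal S_W$.
\item Locally in the smooth topology, $\mathcal S_W\otimes^!h_2^!M$ is the external product of $M$ with a shifted semisimple holonomic module on the Beilinson--Drinfeld Grassmannian. The latter is universally locally acyclic over $\Sigma^I$.
\end{itemize}

Let $\Bun_N^\omega\to\Bun_G$ be the canonically twisted stack of bundles for a maximal unipotent subgroup, and $\psi:\Bun_N^\omega\to\mathbb A^1$ the Whittaker character. The first Whittaker coefficient $c(M)$ is, up to a fixed shift, the de Rham cohomology of the $!$-pullback of $M$ to $\Bun_N^\omega$, twisted by $e^\psi$.

\begin{theorem}[See {\cite[Section 1]{GLC1}} and \cite{GLC5}]\label{glc}
There is an action $*$ of $\QCoh(\LS)$ on $D(\Bun_G)$ such that $H_W(M)=W_\univ*M$, compatibly with morphisms of representations and with the functors $\delta^!$. There is a $\QCoh(\LS)$-linear equivalence
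\[\mathbb L:D(\Bun_G)\to\mathrm{IndCoh}_{\mathrm{Nilp}}(\LS),\]
and its composite $\mathbb L_0$ with the natural functor to $\QCoh(\LS)$ satisfies $\Gamma(\LS,\mathbb L_0M)=c(M)$.
\end{theorem}

In this statement a flat bundle on $\Sigma^I$ is regarded as a $D$-module by tensoring it with the dualizing complex $\omega_{\Sigma^I}$. The functors $\mathbb L$ and $\mathbb L_0$ agree over the smooth stack $\M$, and we set $\widehat M=(\mathbb L_0M)|_\M$. The higher Whittaker coefficients of $M$ are
\begin{equation}\label{coeff}
c_W(M):=(c\otimes\mathrm{id})(H_WM)=\Gamma(\LS,W_\univ\otimes\mathbb L_0M)\in D(\Sigma^I).
\end{equation}
They come with natural maps
\begin{equation}\label{coeffmaps}
c_W(M)\to c_{W'}(M)\quad\text{for each }W\to W',\qquad \delta_*c_{W_J}(M)=\delta_*\delta^!c_W(M)\to c_W(M).
\end{equation}

\subsection{Twistor $D$-modules}\label{twistor}
For a smooth quasi-projective variety $X$, let $\MTM(X)$ be the abelian category of algebraic mixed twistor $D$-modules \cite{Mmixed}. An object is a filtered $\mathcal R$-triple $(\cN',\cN'',\langle\,,\rangle)$. Here $\cN'$ and $\cN''$ are good modules over the ring $\mathcal R$ on $\C_\lambda\times X$ generated by functions and $\lambda TX$, and they are flat over $\C_\lambda$. The sesquilinear pairing relates $\cN'$ at $\lambda$ to $\cN''$ at $-\lambda$, for $|\lambda|=1$. Its values are distributions on $X$ depending continuously on $\lambda$. The functor $\Xi=\cN''|_{\lambda=1}$ to holonomic $D$-modules is exact and faithful. We use bold letters for twistor objects and write $N=\Xi\bN$.

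We need the following results from \cite[Chapters 1, 2]{Sab}, \cite[Chapters 17--19]{Mwild} and \cite[Chapters 7, 11, 14]{Mmixed}. ``Pure'' always includes polarizable.

\begin{enumerate}
\item[(T1)] Every object has a finite weight filtration $\Wt$ with pure graded pieces, and morphisms are strict for $\Wt$. Tate twists shift weights by any integer. Objects on a point are mixed twistor structures. The functors $f_*$, $f^!$ and $\otimes e^\psi$ lift to $D^b\MTM$, together with the usual adjunctions, base change and Kashiwara's equivalence. So does the tensor product with a harmonic bundle pulled back from a smooth projective variety, and this functor is exact and preserves weights and polarizations.
\item[(T2)] If $f$ is projective and $\bN$ is pure of weight $w$, then $H^if_*\bN$ is pure of weight $w+i$, and $f_*\bN\cong\bigoplus_i(H^if_*\bN)[-i]$. These cohomology objects are the direct images of $\mathcal R$-triples. They satisfy the hard Lefschetz theorem, and a polarization of $\bN$ induces polarizations of the primitive parts.
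\item[(T3)] The functor $\Xi$ is an equivalence from pure modules of weight $w$ which are {\it purely imaginary} ($\sqrt{-1}\,\mathbb R$-wild in \cite{Mwild}) to semisimple holonomic $D$-modules. Being purely imaginary is preserved by projective direct images, by the harmonic twists of (T1), and by taking nearby cycles and grading by the monodromy filtration.
\end{enumerate}

In \cite{Mwild}, (T3) is stated for projective $X$; the quasi-projective case follows by minimal extension. On a singular variety we use modules on a smooth ambient variety that are supported on it. A complex is {\it pure of weight $w$} if its $i$-th cohomology is pure of weight $w+i$ for all $i$.

\section{Nahm transforms and their induced maps}\label{nahm}

For a bounded holonomic complex $N$ on $\Sigma^I$ and a representation $W$ of $\LG^I$, consider the perfect complex
\[\Nahm(N,W):=\Gamma_\dR(\Sigma^I,N\otimes W_\univ)\]
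on $\M$. It is functorial in $N$ and $W$, and the projection formula gives
\begin{equation}\label{projection}
\Nahm(\delta_*N,W)\cong\Nahm(N,W_J).
\end{equation}

\subsection{Bundles on the twistor space}
The pairing of a twistor $D$-module is only continuous in $\lambda$, so we need the following form of the twistor transform.

\begin{lemma}\label{ward}
Let $S$ be a hyperk\"ahler manifold and $\cH$ a holomorphic vector bundle on $S\times\C$. Suppose we are given sesquilinear pairings $\langle\,,\rangle:\cH_{(s,\lambda)}\times\cH_{(s,-\lambda)}\to\C$, for $|\lambda|=1$, such that:
\begin{enumerate}
\item[(i)] for local holomorphic sections $u,v$, the function $\langle u,v\rangle$ is continuous in $(s,\lambda)$ and is $J_\lambda$-holomorphic in $s$;
\item[(ii)] on each line $\{s\}\times\C$ there is a holomorphic frame with $\langle e_j,e_k\rangle=\delta_{jk}$.
\end{enumerate}
Then the span $H_s$ of this frame is well defined, and the spaces $H_s$ determine a hyperholomorphic connection on $\cH|_{\lambda=1}$. A holomorphic map between two such bundles which preserves the spaces $H_s$ is parallel at $\lambda=1$.
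\end{lemma}

\begin{proof}
Hyperk\"ahler structures are real analytic. We first show that the function $f(s,\theta)=\langle u,v\rangle(s,e^{i\theta})$ is real analytic near a given point $(s_0,\theta_0)$.

Choose local holomorphic coordinates $(w,\lambda)$ on the twistor space. For real $\theta$, the function $f$ is holomorphic in $w$ by (i), and $w$ is real analytic in $(s,\theta)$. Hence $f(\cdot,\theta)$ extends holomorphically to a polydisc about $s_0$ in the complexification of $S$, and this polydisc is independent of $\theta$. For real $s$, expanding $u$ and $v$ in the frame of (ii) gives $f=\sum_ju_j(\lambda)\overline{v_j(-1/\bar\lambda)}$. Hence $f(s,\cdot)$ extends holomorphically to a disc about $\theta_0$ which is independent of $s$. By the Bernstein--Siciak cross theorem \cite{JP}, a function with these two extension properties is real analytic.

Being real analytic on $|\lambda|=1$ and holomorphic in $w$, the function $\langle u,v\rangle$ extends uniquely to a holomorphic function near this hypersurface. Let $\tau(s,\lambda)=(s,-1/\bar\lambda)$. We obtain a holomorphic pairing of $\cH$ with $\overline{\tau^*\cH}$ near $|\lambda|=1$, and it is perfect by (ii). Use it to glue $\cH$ over $|\lambda|\le1$ to the dual of $\overline{\tau^*\cH}$ over $|\lambda|\ge1$.

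By (ii), the resulting holomorphic bundle on $S\times\mathbb P^1$ is trivial on each $\{s\}\times\mathbb P^1$, with space of sections $H_s$. By the twistor transform \cite{KV}, the $H_s$ form a smooth bundle $H$ with a connection whose $(0,1)$-part for each $J_\lambda$ is the holomorphic structure of the glued bundle over $\lambda$. Its curvature therefore has type $(1,1)$ for every $J_\lambda$.

Since $J_{-1}=-J_1$, this connection is the sum of the $\bar\partial$-operators of $\cH|_{\lambda=1}$ and $\cH|_{\lambda=-1}$. This proves the last assertion of the lemma. It also shows, by (i) at $\lambda=\pm1$, that the positive definite form $\langle\,,\rangle$ on $H$ is parallel.
\end{proof}

\subsection{The pure case}

\begin{proposition}\label{pure}
Let $\bN$ be a pure twistor $D$-module on $Y=\Sigma^I$, and $W$ a representation of $\LG^I$.
\begin{enumerate}
\item The jump loci of $\Nahm(N,W)$ are trianalytic.
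\item If $S\subset\M$ is a hyperk\"ahler suborbifold on which all $\dim H^i(Y,N\otimes W_\sigma)$ are constant, then each $H^i(\Nahm(N,W)|_S)$ is a hyperholomorphic bundle.
\item The following maps between such bundles are parallel: those induced by morphisms of pure modules of the same weight, by morphisms of representations and by \eqref{projection}, and the connecting maps of an extension $0\to\bN'\to\bN''\to\bN\to0$ in which $\bN'$ and $\bN$ are pure of weights $w-1$ and $w$.
\end{enumerate}
\end{proposition}

\begin{proof}
After a Tate twist and a choice of polarization, we may assume that $\bN=(\cN,\cN,\langle\,,\rangle)$ has weight $0$. Let $p:(\M\times\C)\times Y\to\M\times\C$ be the projection, and put
\[\mathcal K=p_*\mathrm{DR}_Y(\cN\otimes\cW).\]
Over a disc in $\C_\lambda$, the good module $\cN$ has a resolution by induced modules $\mathcal R\otimes\mathcal F$ with $\mathcal F$ a vector bundle. Grauert's theorem then shows that $\mathcal K$ is a perfect complex whose formation commutes with base change. Its restriction to $\lambda=1$ is the analytification of $\Nahm(N,W)$. Its cohomology on the line $\{\sigma\}\times\C$ underlies the cohomology of the pure module $\bN\otimes W_\sigma$, so it is locally free by (T2).

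Thus $\dim H^i(\mathcal K_{(\sigma,\lambda)})$ does not depend on $\lambda$. The jump loci of $\mathcal K$ are therefore analytic subsets of the form $Z\times\C$, which proves (1).

For (2), the sheaves $\cH^i=H^i(\mathcal K|_{S\times\C})$ are vector bundles and commute with base change. On each twistor line, the direct image of $\mathcal R$-triples pairs $\cH^{-i}$ with $\cH^i$. We check condition (i) of Lemma \ref{ward} for this pairing.

Using a partition of unity on $Y$, represent a local section of $\cH^{\pm i}$ by a cocycle $\sum_an_a\otimes\eta_a$ in the $C^\infty$ de Rham complex along $Y$. Here the sum is finite and $n_a$ is a local section of $\cN$. The form $\eta_a$ is a smooth $\cW$-valued form on $Y$, compactly supported in the domain of $n_a$, and killed by $\nabla^{0,1}_{J_\lambda}$ and $\bar\partial_\lambda$. By definition \cite[Section 1.6]{Sab}, the pairing of two such classes is, up to universal constants and powers of $\lambda$,
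\[\sum_{a,b}\int_Y\langle n_a,n'_b\rangle\cdot h\bigl(\eta_a(s,\lambda),\eta'_b(s,-\lambda)\bigr).\]
The distributions $\langle n_a,n'_b\rangle$ are continuous in $\lambda$ and independent of $s$. The test forms are smooth in $(s,\lambda)$. They are $J_\lambda$-holomorphic in $s$, because $\nabla$ is unitary and $J_{-\lambda}=-J_\lambda$ for $|\lambda|=1$. This gives (i).

An ample class on $Y$ induces holomorphic maps $\ell:\cH^i\to\cH^{i+2}$. Applying (T2) on each line, we see that $\cH^\bullet$ has a Lefschetz decomposition into holomorphic subbundles. On the primitive part of $\cH^{-i}$ consider $\langle\,\cdot\,,\ell^i\,\cdot\,\rangle$, multiplied by the constant and the power of $\lambda$ given by the Tate twist. It satisfies (i). On each line it defines a polarized twistor structure of weight $0$, which is condition (ii). Lemma \ref{ward} now gives (2).

The spaces $H_s$ so obtained are the sections of the twistor structure $H^i(Y,\bN\otimes W_s)$ after a twist to weight $0$. In particular they do not depend on the polarization. Each map in (3) is defined on the $\mathcal R$-modules, so it extends to a holomorphic map of the bundles $\cH^\bullet$. On each line it is a morphism between pure twistor structures of the same weight; for the connecting map this holds because $w+i=(w-1)+(i+1)$. It therefore preserves the spaces $H_s$, and it is parallel by Lemma \ref{ward}.
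\end{proof}

\subsection{The mixed case}

\begin{definition}
A {\it mixed hyperholomorphic bundle} on a stratum $S$ is an algebraic vector bundle together with a finite filtration $\Wt$ by subbundles, a hyperholomorphic connection on each $\Gr^\Wt_w$, and on each fibre a mixed twistor structure with weight filtration $\Wt$. A {\it morphism} is a bundle map which underlies a morphism of mixed twistor structures on each fibre and is parallel on $\Gr^\Wt$.
\end{definition}

These objects form an abelian category, in which kernels and cokernels are those of the underlying bundles. Indeed, by strictness, the rank of a morphism at a point is the sum of its ranks on the graded pieces, and $\Gr^\Wt$ commutes with kernels and cokernels. Parallel maps have constant rank since $S$ is connected, and their kernels and cokernels are again hyperholomorphic.

\begin{proposition}\label{mixed}
Consider finitely many pairs $(\bN,W)$, with $\bN\in D^b\MTM(\Sigma^I)$ for various $I$. Consider also finitely many maps between their Nahm transforms, each induced by a morphism in $D^b\MTM$, by a morphism of representations, or by \eqref{projection}. Then there is a hyperk\"ahler stratification such that, on each stratum $S$, all the $H^i(\Nahm(N,W)|_S)$ are mixed hyperholomorphic bundles and the given maps are morphisms. The mixed twistor structure at $\sigma$ is $H^i(\Sigma^I,\bN\otimes W_\sigma)$.
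\end{proposition}

\begin{proof}
Represent the objects by bounded complexes, and the morphisms by roofs of chain maps. Finitely many pure modules $\Gr^\Wt_w\bN^p$ occur. By Lemma \ref{strata} and Proposition \ref{pure}(1), there is a hyperk\"ahler stratification on whose strata Proposition \ref{pure}(2) applies to all of them.

Filter $\bN$ by the subcomplexes $F_m$ with terms $F_m^p=\Wt_{m+p}\bN^p$. The quotient
\[F_m/F_{m-1}=\bigoplus_p(\Gr^\Wt_{m+p}\bN^p)[-p]\]
has zero differential and is pure of weight $m$. We obtain a spectral sequence of sheaves on $S$ converging to $H^\bullet(\Nahm(N,W)|_S)$, whose first page consists of hyperholomorphic bundles. Its first differential is the sum of the maps induced by $\Gr^\Wt_w\bN^p\to\Gr^\Wt_w\bN^{p+1}$ and the connecting maps of $\Wt_w\bN^p/\Wt_{w-2}\bN^p$. It is parallel by Proposition \ref{pure}(3). Hence the second page consists of hyperholomorphic bundles and commutes with passage to fibres.

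On the fibre at $\sigma$ we have a spectral sequence of mixed twistor structures, in which the term of index $m$ and total degree $i$ is pure of weight $m+i$. All later differentials connect different weights. They vanish on every fibre, and hence on $S$. So the abutment is a vector bundle. Its filtration is the fibrewise weight filtration, shifted by $i$, and has hyperholomorphic graded pieces.

Chain maps, morphisms of representations and \eqref{projection} respect $F_\bullet$. They are parallel on the first page by Proposition \ref{pure}(3), so they induce morphisms. A quasi-isomorphism induces a bijective morphism, which is invertible. This handles roofs.
\end{proof}

\section{The diagonal of the stack of local systems}\label{diagonal}

In this section $\mathbb G=\LG\times\LG$, so that $\LS\times\LS$ is the stack of $\mathbb G$-local systems. We resolve the structure sheaf of the diagonal by complexes which will give rise to Nahm transforms.

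\subsection{Flat sections}
For a rational representation $R$ of $\mathbb G^I$, let
\[\Ch_I(R)=\Gamma_\dR(\Sigma^I,\omega_{\Sigma^I}\otimes R_\univ)\in\QCoh(\LS\times\LS)\]
be the complex of chains with coefficients in $R_\univ$. We drop $I$ when it has one element. The K\"unneth formula reads $\Ch_I(R)\otimes\Ch_{I'}(R')=\Ch_{I\sqcup I'}(R\boxtimes R')$. We call a map between direct sums of such complexes {\it elementary} if it is a linear combination of composites of maps induced by morphisms of representations and of push-forwards $\delta_*:\Ch_J(R_J)\to\Ch_I(R)$.

For an affine $\mathbb G$-variety $Y$, the stack $\Maps(\Sigma_\dR,[Y/\mathbb G])$ of flat sections is affine over $\LS\times\LS$. Let $\cP_Y$ be the direct image of its structure sheaf (see \cite[Section 4.6]{BD} for this algebra as a chiral homology). If $Y$ is a vector space, then the flat sections form the complex dual to $\Ch(Y^*)$, and $\cP_Y=\Sym\Ch(Y^*)$.

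Evaluating functions on the universal flat section gives a map $\epsilon:\Ch(\cO(Y))\to\cP_Y$. Evaluation is a homomorphism of algebras. Hence the composite
\begin{equation}\label{mult}
\Ch(\cO(Y)\otimes\cO(Y))\xrightarrow{\delta_*}\Ch(\cO(Y))^{\otimes2}\xrightarrow{\epsilon\otimes\epsilon}\cP_Y^{\otimes2}\to\cP_Y
\end{equation}
equals multiplication in $\cO(Y)$ followed by $\epsilon$.

Let $X\subset Y$ be a closed invariant subvariety with ideal $\mathfrak a$. Let $R\to\mathfrak a$ be a map of representations whose image generates $\mathfrak a$. Multiplication by $\epsilon$ gives a sequence with zero composite
\begin{equation}\label{sequence}
\cP_Y\otimes\Ch(R)\xrightarrow{\mu_R}\cP_Y\longrightarrow\cP_X.
\end{equation}

\begin{lemma}\label{exact}
Suppose that $Y$ is smooth and $X$ is a finite union of closed orbits. Let $F$ be an additive functor from $\QCoh(\LS\times\LS)$ to vector spaces which commutes with filtered colimits. Then the sequence
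\[F(\cP_Y\otimes\Ch(R))\to F(\cP_Y)\to F(\cP_X)\to0\]
is exact.
\end{lemma}

\begin{proof}
{\it Independence of $R$.} The map $\mu_R$ factors through $\mu_{\mathfrak a}$. Conversely, the surjection $\cO(Y)\otimes R\to\mathfrak a$ splits because $\mathbb G$ is reductive, so $\mu_{\mathfrak a}$ factors through $\mu_R$ by \eqref{mult}. The statement therefore does not depend on $R$.

{\it \'Etale localization.} Let $B=\cO(Y)^{\mathbb G}$. Evaluation at a point $x\in\Sigma$ makes \eqref{sequence} a sequence of $B$-modules. Let $B\to B'$ be \'etale, and let $X'\subset Y'$ be the base change of $X\subset Y$. Since $\Sigma$ is connected, the evaluation map $\Maps(\Sigma_\dR,\Spec B)\to\Spec B$ is an isomorphism on classical truncations, and likewise for $B'$. The infinitesimal lifting property of \'etale maps then gives
\[\Maps(\Sigma_\dR,\Spec B')=\Maps(\Sigma_\dR,\Spec B)\times_{\Spec B}\Spec B'.\]
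As $\Maps(\Sigma_\dR,-)$ preserves fibre products, the sequence \eqref{sequence} for $(Y',X',R)$ is obtained from that for $(Y,X,R)$ by applying $\otimes_BB'$.

By Lazard's theorem $B'$ is a filtered colimit of finite free $B$-modules. So $F(P\otimes_BB')=F(P)\otimes_BB'$ for every $B$-module $P$ in $\QCoh(\LS\times\LS)$. Exactness therefore passes to \'etale base changes, and it can be checked on an \'etale cover of $\Spec B$.

{\it The local models.} Distinct closed orbits have distinct images in $\Spec B$. By Luna's slice theorem \cite{Luna} we are thus reduced to two cases. In the first, $X$ is empty. We may then take $R=\C$, and $\mu_R$ is split by the class of the point $x$.

In the second, $Y=\mathbb G\times^L\mathfrak m$ for a reductive subgroup $L$ and a representation $\mathfrak m$ of $L$, and $X=\mathbb G/L$ is the zero section. Let $q:\Maps(\Sigma_\dR,BL)\to\LS\times\LS$ be the natural map. Then $\cP_X=q_*\cO$ and $\cP_Y=q_*\Sym\Ch(\mathfrak m^*)$. Choose a representation $R$ of $\mathbb G$ with an $L$-equivariant surjection $R\to\mathfrak m^*$. Its elements define fibrewise linear functions on $Y$ which generate $\mathfrak a$. By the projection formula, $\mu_R$ is the direct image of
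\[\Sym\Ch(\mathfrak m^*)\otimes\Ch(R)\to\Sym\Ch(\mathfrak m^*).\]
Since $R\to\mathfrak m^*$ splits over $L$, this map is a split surjection onto $\Sym^{>0}\Ch(\mathfrak m^*)$. So \eqref{sequence} is split right exact.
\end{proof}

\subsection{A finite presentation}
Fix a faithful representation $V$ of $\LG$. Let $\mathbb G$ act on $E=\End(V)$ by left and right multiplication, so that $E^*=V^*\boxtimes V$. Put
\[\cA=\Ch(E^*),\qquad P_d=\bigoplus_{k=1}^d\Sym^k\cA.\]
The perfect complex $\Sym^k\cA$ is the image of an elementary idempotent of $\cA^{\otimes k}$, namely the average of the permutations.

Since $\LG$ is semisimple, it lies in $SL(V)$ and is closed in $E$. Thus $X=\LG\sqcup\{0\}$ is a union of two closed orbits. Choose a finite-dimensional representation $R\subset\Sym^{>0}E^*$ which generates its ideal, and write $\mu=\mu_R$. Let $\cO_\Delta$ be the direct image of the structure sheaf under the diagonal of $\LS$. Then $\cP_X=\cO_\Delta\oplus\cO$, and we let $e:\Sym^{>0}\cA\to\cO_\Delta$ be the natural map.

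\begin{proposition}\label{finite}
Over $\M\times\LS$, for every sufficiently large $d$, the map $e:P_d\to\cO_\Delta$ has a section $s$. Moreover there are integers $d'$ and $d''\ge d$ such that $\mu$ maps $Q:=\Sym^{\le d'}\cA\otimes\Ch(R)$ to $P_{d''}$, and the map $1-se:P_d\to P_d\subset P_{d''}$ factors through $\mu:Q\to P_{d''}$. This last map is induced by an elementary map.
\end{proposition}

\begin{proof}
The map $\cP_E\to\cO$ given by $0\in X$ is the projection to $\Sym^0\cA$. So Lemma \ref{exact} gives exact sequences
\begin{equation}\label{positive}
F(\Sym\cA\otimes\Ch(R))\to F(\Sym^{>0}\cA)\to F(\cO_\Delta)\to0.
\end{equation}
Because $\M$ is the stable locus, the diagonal $\M\to\M\times\LS$ is a finite morphism. Its image lies in the smooth stack $\M\times\M$, so $\cO_\Delta$ is perfect on $\M\times\LS$. Perfect complexes on this stack are compact \cite{DG}. We may therefore take $F=\Hom_{\M\times\LS}(P,-)$ for any perfect complex $P$.

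Taking $P=\cO_\Delta$ in \eqref{positive} gives a section $s$, which lands in some $P_d$ by compactness. Now take $P=P_d$. The map $1-se$ is killed by $e$, so it factors through $\mu$. Compactness again gives $d'$ and $d''$.

Finally, lift $R$ equivariantly to $\bigoplus_{j\ge1}(E^*)^{\otimes j}$. By \eqref{mult}, on $\Sym^k\cA\otimes\Ch(R)$ the map $\mu$ is obtained by symmetrization from the elementary maps
\[\cA^{\otimes k}\otimes\Ch(R)\to\cA^{\otimes k}\otimes\Ch((E^*)^{\otimes j})\xrightarrow{\delta_*}\cA^{\otimes(k+j)}.\qedhere\]
\end{proof}

\section{The dual brane}\label{dual}

In this section $M=\pi_*M_0$ is as in Theorem B. Theorem A concerns the case in which $\pi$ is the identity.

\subsection{The Whittaker coefficients}
We first express $c$ in terms of varieties. Adding a level structure of high order at a point of $\Sigma$ presents $\Bun_N^\omega$ as the quotient of an affine space $\mathbb A$ by a unipotent group. The image of $\mathbb A$ in $\Bun_G$ lies in an open substack $[U/GL_n]$, where $U$ is a smooth quasi-projective variety. Vector bundles on $\mathbb A$ are trivial, so the map $\mathbb A\to\Bun_G$ lifts to a map $f:\mathbb A\to U$. We fix these choices. Up to a fixed shift we then have
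\begin{equation}\label{chart}
c(M)=\Gamma_\dR\bigl(\mathbb A,f^!(M|_U)\otimes e^\psi\bigr).
\end{equation}
We also write $c$ for this functor on $D(U)$. By (T1) it lifts to a functor $\bc$ on $D^b\MTM(U)$, and likewise to a functor $\bc:D^b\MTM(U\times\Sigma^I)\to D^b\MTM(\Sigma^I)$.

\begin{proposition}\label{lift}
The complexes $c_W(M)$ lift to objects $\bc_W\in D^b\MTM(\Sigma^I)$ in such a way that all the maps \eqref{coeffmaps} lift too.
\end{proposition}

\begin{proof}
Pull back the Hecke stack to $U$ along $h_1$ and to $\cY$ along $h_2$. Let $X_I$ be the part of the result lying over the supports of the Satake sheaves under consideration. It is a quasi-projective variety with a map $r:X_I\to U\times\Sigma^I$, and $r$ is projective if $\pi$ is the identity. Let $M_W$ be the $!$-tensor product on $X_I$ of the pullbacks of $M_0$ and $\mathcal S_W$. Base change and the projection formula give
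\[H_W(M)|_{U\times\Sigma^I}=r_*M_W.\]

By Section \ref{langlands}, $M_W$ is a shifted semisimple holonomic module which is locally acyclic over $\Sigma^I$, and $\delta^!M_W\cong M_{W_J}$. By (T3) it has a purely imaginary lift $\bM_W$, pure of weight $0$, and this lift is functorial in $W$.

We claim that the isomorphism $\delta^!M_W\cong M_{W_J}$ lifts. For a bijection $I\to J$ this follows from (T3). By composition it remains to treat the case in which $\delta$ is the inclusion of a divisor, with local equation $t$. Local acyclicity implies that the vanishing cycles of $M_W$ along $t$ are zero. Since $\Xi$ is faithful, so are those of $\bM_W$. Hence the nilpotent monodromy operator on the nearby cycles is zero, and $\delta^!\bM_W$ is the nearby cycle module, with the usual shift and twist. It is therefore pure of weight $0$ and purely imaginary. Now (T3) proves the claim.

By adjunction we get morphisms $\delta_*\bM_{W_J}\to\bM_W$. Since $\bc\circ r_*$ commutes with $\delta_*$, the objects $\bc_W=\bc(r_*\bM_W)$ have the required properties.
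\end{proof}

\subsection{The induced structure on the Langlands transform}
For $P\in\QCoh(\M\times\LS)$, put
\[\mathbb F(P)=p_{1*}(P\otimes p_2^*\mathbb L_0M)\in\QCoh(\M).\]
The projection formula and \eqref{coeff} give
\begin{equation}\label{transform}
\mathbb F(\cO_\Delta)=\widehat M,\qquad \mathbb F(\Ch_I(W'\boxtimes W))=\Nahm(c_W(M),W').
\end{equation}
The pairing of $W^*$ with $W$, followed by the degree of a chain, defines a map $\Ch_I(W^*\boxtimes W)\to\cO_\Delta$. It induces
\[\ev_W:\Nahm(c_W(M),W^*)\to\widehat M.\]
For $W=V^{\boxtimes k}$ this is the map induced by $e$ on $\cA^{\otimes k}$.

\begin{theorem}\label{main}
The complex $\widehat M$ is perfect. For large $d$ there is a hyperk\"ahler stratification on whose strata $S$ every $H^i(\widehat M|_S)$ is a mixed hyperholomorphic bundle, in such a way that
\begin{equation}\label{quotient}
\ev:\bigoplus_{k=1}^dH^i\bigl(\Nahm(c_{V^{\boxtimes k}}(M),V^{*\boxtimes k})|_S\bigr)\longrightarrow H^i(\widehat M|_S)
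\end{equation}
is a surjective morphism. The support and the jump loci of $\widehat M$ are trianalytic.
\end{theorem}

\begin{proof}
By Proposition \ref{finite}, $\widehat M$ is a direct summand of $\mathbb F(P_d)$. The latter is perfect by \eqref{transform}, since the $c_W(M)$ are bounded holonomic complexes by Proposition \ref{lift}.

Every finite-dimensional representation of $\mathbb G^I$ is a sum of representations $W'\boxtimes W$, and every morphism between these is a sum of external products of morphisms. Under \eqref{transform}, the push-forward $\delta_*$ of chains becomes
\[\Nahm(c_{W_J}(M),W'_J)\cong\Nahm(\delta_*c_{W_J}(M),W')\to\Nahm(c_W(M),W').\]
By Proposition \ref{lift}, $\mathbb F$ therefore takes each elementary map to a linear combination of composites of the maps allowed in Proposition \ref{mixed}.

Apply Proposition \ref{mixed} to the finitely many elementary maps which define $P_{d''}$, $Q$ and $\mu$. Fix a stratum $S$ and write $H(P)=H^i(\mathbb F(P)|_S)$. Then $H(P_d)\subset H(P_{d''})$ and $H(\mu):H(Q)\to H(P_{d''})$ are morphisms of mixed hyperholomorphic bundles.

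The map $H(e)$ is surjective on $H(P_d)$ because $es=1$. It kills the image of $H(\mu)$ because $e\mu=0$. Conversely, its kernel in $H(P_d)$ is fixed by $H(1-se)$, so it lies in the image of $H(\mu)$ by Proposition \ref{finite}. Hence
\[H^i(\widehat M|_S)=H(P_d)\big/\bigl(H(P_d)\cap\operatorname{im}H(\mu)\bigr).\]
The right-hand side is formed in the abelian category of mixed hyperholomorphic bundles. This gives the required structure and shows that \eqref{quotient} is a morphism. Note that the section $s$ is not required to respect any of this structure.

All cohomology sheaves of $\widehat M|_S$ are locally free, so the functions $\dim H^i(\widehat M_\sigma)$ are constant on strata. The support and the jump loci are thus closed unions of strata, and Lemma \ref{strata} applies.
\end{proof}

\begin{remark}\label{unique}
Up to refinement of the stratification, this is the unique mixed hyperholomorphic structure for which every $\ev_W$ induces a morphism. In particular it does not depend on $V$ or $d$. Uniqueness holds because \eqref{quotient} is surjective. For existence, a given irreducible $W$ is a summand of $V'^{\boxtimes I}$ for some $V'\supset V$. In the structure built from $V'$ and a large enough $d$, both $\ev_W$ and \eqref{quotient} are morphisms, so this structure agrees with the one built from $V$.
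\end{remark}

\subsection{The semisimple case}

\begin{proposition}\label{purity}
If $M$ is semisimple holonomic, then for every $\sigma\in\M$ and every $i$ the mixed twistor structure on $H^i(\widehat M_\sigma)$ has a single weight.
\end{proposition}

\begin{proof}
We may assume that $\widehat M_\sigma\ne0$. Let $k_\sigma\in\QCoh(\LS)$ be the direct image of $\C$ under $\sigma:\Spec\C\to\LS$. Let $P$ be the restriction of $\bigoplus_{k=1}^d\cA^{\otimes k}$ to $\{\sigma\}\times\LS$. By Proposition \ref{finite}, $e$ gives a split surjection $P\to k_\sigma$, and hence a split surjection
\begin{equation}\label{split}
P*M\longrightarrow k_\sigma*M.
\end{equation}
Applying $c$ to \eqref{split} and taking cohomology gives the fibre of \eqref{quotient} at $\sigma$. We study the two sides of \eqref{split} in turn.

{\it The source.} In the notation of Proposition \ref{lift}, let $r_U$ be the composite of $r$ with the projection to $U$. Then $T=(P*M)|_U$ underlies
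\[\bT=\bigoplus_{k=1}^dr_{U*}\bigl(\bM_{V^{\boxtimes k}}\otimes V_\sigma^{*\boxtimes k}\bigr).\]
By base change and the projection formula, $H^i\bc(\bT)$ is the mixed twistor structure on the fibre at $\sigma$ of the source of \eqref{quotient}. The maps $r_U$ are projective. So (T2) and (T3) give a finite decomposition
\[\bT\cong\bigoplus_a\bT_a[-n_a],\]
where $\bT_a$ is pure of weight $n_a$ and purely imaginary, and $T_a$ is a simple $D$-module.

{\it The target.} The sheaf $k_\sigma$ is supported at a closed point of $\LS$ lying in the smooth locus, so it may be regarded as an object of $\mathrm{IndCoh}_{\mathrm{Nilp}}(\LS)$. Let $F_\sigma=\mathbb L^{-1}(k_\sigma)$ be the corresponding Hecke eigensheaf. The projection formula gives $k_\sigma\otimes\mathbb LM\cong k_\sigma\otimes_\C\widehat M_\sigma$. By Theorem \ref{glc} we therefore have
\[k_\sigma*M\cong F_\sigma\otimes_\C\widehat M_\sigma,\qquad c(F_\sigma)=\Gamma(\LS,k_\sigma)=\C.\]
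By \eqref{split}, a shift of $F_\sigma|_U$ is a direct summand of $T$. It is therefore itself a finite sum of shifted simple modules. Since $c(F_\sigma)=\C$, exactly one of these summands, say $F_0[-n]$, is not killed by $c$. Projecting onto it gives a split surjection
\[q:T\longrightarrow T':=F_0[-n]\otimes_\C\widehat M_\sigma.\]
Here $c(T')=\widehat M_\sigma$, and $c(q)$ still induces the fibre of \eqref{quotient}.

{\it Comparison.} For each $j$, the map $H^j(q):\bigoplus_{n_a=j}T_a\to H^j(T')$ is a surjection of semisimple modules. So the sum of some of these $T_a$ maps isomorphically onto $H^j(T')$. Let $\bT''\subset\bT$ be the sum, over all $j$, of the corresponding summands $\bT_a[-n_a]$. Then $q:T''\to T'$ is a quasi-isomorphism. It follows that the composite
\[H^i\bc(\bT'')\longrightarrow H^i\bc(\bT)\longrightarrow H^i(\widehat M_\sigma)\]
is a bijective morphism of mixed twistor structures, and so an isomorphism.

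Each chosen $T_a$ is isomorphic to $F_0$. By (T3), $\bT_a$ is the Tate twist to weight $n_a$ of the purely imaginary lift $\mathbf F_0$ of weight $0$. The cohomology of $\bc(\mathbf F_0)$ is one-dimensional and lies in degree $-n$. Being one-dimensional, it has a single weight $w_0$. Hence $\bc(\bT_a[-n_a])$ lies in degree $n_a-n$ and has weight $w_0+n_a$. We conclude that $H^i(\widehat M_\sigma)$ is pure of weight $w_0+n+i$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Theorem \ref{main} gives perfectness and (1). On a stratum $S$, the weight filtration of $H^i(\widehat M|_S)$ is a filtration by subbundles. Since $S$ is connected, Proposition \ref{purity} shows that it has at most one non-zero graded piece. So the bundle is itself hyperholomorphic, which is (2).
\end{proof}

\section{The real forms}\label{real}

\subsection{The Higgs bundles}
Let $G_r$ be a real form of $G$, with maximal compact subgroup $H$ and Cartan decomposition $\mathfrak g_r=\mathfrak h\oplus\mathfrak m$. A $G_r$-Higgs bundle is an $H_\C$-bundle together with a holomorphic one-form valued in the associated $\mathfrak m_\C$-bundle. By Serre duality, these one-forms are the covectors on $\Bun_G$ which are conormal to
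\[\pi:\Bun_{H_\C}\to\Bun_G.\]
The $D$-module which quantizes the brane of $G_r$-Higgs bundles is accordingly $M_{G_r}=\pi_*\omega_{\Bun_{H_\C}}$. Up to normalization it is the $*$-period sheaf of the symmetric space $G/H_\C$ in the sense of \cite{BZSV}.

\begin{proof}[Proof of Theorem B]
The general statement is contained in Theorem \ref{main}. For a real form, $H_\C$ is reductive and so $G/H_\C$ is affine. The fibres of $\pi$ are the schemes of sections of $G/H_\C$-bundles on the projective curve $\Sigma$, and thus $\pi$ is affine and of finite type. The stack $\Bun_{H_\C}$ is smooth, so its dualizing complex is a shift of a semisimple holonomic module. Hence Theorem \ref{main} applies to $M_{G_r}$.
\end{proof}

The same argument applies to each connected component of $\Bun_{H_\C}$, that is, to each topological type of $G_r$-Higgs bundle separately.

\subsection{Comments on mirror symmetry}
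The strata in Theorems A and B are complex for $J_0$, and the hyperholomorphic bundles on them are $J_0$-holomorphic. They thus define analytic objects on the moduli space of stable $\LG$-Higgs bundles, with no restriction on the spectral curves. We have not compared these with the Fourier--Mukai transform along smooth Hitchin fibres.

For a real form, Theorem B shows that the support of the dual brane in $\M$ is hyperk\"ahler. It does not identify this support with the locus conjectured in \cite{BS}, and we have not shown that the weight filtration has a single step.

Finally, our results say nothing about reducible local systems. For the two real forms studied in \cite{BBS}, the conjectured support for $SO_0(1,3)$ is the locus of $SO(3,\C)$-Higgs bundles, which meets $\M$. The conjectured support for $SO^*(4)$ consists of Higgs bundles with positive-dimensional automorphism groups, and so lies outside $\M$.

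\end{document}
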